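\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[width=15.2cm,top=3.5cm,bottom=3.5cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\ddc}{dd^c}
\newcommand{\dbar}{\bar\partial}
\newcommand{\B}{\mathbb{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hX}{\widehat X}
\newcommand{\homega}{\widehat\omega}

\title{H\"older continuity of Monge-Amp\`ere potentials at isolated singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be a big and semi-ample line bundle on a compact K\"ahler manifold $X$ with semi-positive anticanonical class, and suppose that $L$ contracts $X$ onto a variety with isolated singularities. Do and Vu showed that solutions of complex Monge-Amp\`ere equations in $c_1(L)$ with $L^p$ density ($p>1$) are $\log^M$-continuous for all $M>0$. We give a short proof of their theorem, which yields H\"older continuity. The proof also applies to K\"ahler-Einstein potentials on projective varieties with isolated log terminal singularities.
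\end{abstract}

\maketitle

\noindent
\textbf{\textit{Mathematics Subject Classification 2020:}} 32U15, 32W20, 32Q20.

\section{Introduction}

Fix a compact K\"ahler manifold $(X,\omega)$ of dimension $n$, a big and semi-ample line bundle $L$ on $X$, and a smooth form $\theta\in c_1(L)$. This note concerns the $\theta$-psh solution of the equation
\begin{equation}\label{eq-MA}
(\theta+\ddc u)^n=f\omega^n,\qquad \sup_X u=0,
\end{equation}
in which $f\ge0$ belongs to $L^p$ for some $p>1$ and $f\omega^n$ has mass $\int_X\theta^n$. If $L$ is ample, $u$ is H\"older continuous by a theorem of Ko{\l}odziej \cite{Kol}. In general $u$ is bounded \cite{EGZ} and continuous \cite{CGZ,DZ}, and it is locally H\"older continuous off the non-K\"ahler locus $N$ of $c_1(L)$ \cite{DDGHKZ}. The difficulty is to estimate its modulus of continuity near $N$.

The sections of a sufficiently divisible power of $L$ define a birational morphism
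$$\Phi:X\to X'\subset\CP^d$$
onto a normal variety \cite[Theorem 2.1.27]{Laz}. Call $u$ \emph{$\log^M$-continuous} if $|u(x)-u(y)|$ is bounded by a constant times $|\log\dist(x,y)|^{-M}$, the distance being that of a smooth metric on $X$. Do and Vu \cite[Theorem 1.1]{DV} obtained this property for all $M$ when $-c_1(K_X)$ is semi-positive and $X'$ has isolated singularities. We prove their theorem in the following stronger form.

\begin{theorem}\label{th-main}
Suppose that $X'$ has finitely many singular points, and that $-c_1(K_X)$ is semi-positive or, more generally, contains a closed positive current with bounded potentials. Then the solution $u$ of \eqref{eq-MA} is H\"older continuous on $X$. In particular, it is $\log^M$-continuous for every $M>0$.
\end{theorem}

More precisely, $u$ is the sum of a smooth function and the pull-back of a H\"older continuous function on $X'$. H\"older estimates across singular points are known in some geometric situations, such as smoothable K\"ahler-Einstein varieties \cite{GKSS} and limits of the K\"ahler-Ricci flow \cite{LTZ}. For the Dirichlet problem near an isolated singularity, see \cite{GGZ} for continuity and \cite{CG} for H\"older continuity away from the singular point. We do not know of an earlier H\"older estimate for general $L^p$ densities in the setting of Theorem \ref{th-main}.

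The assumption on $K_X$ enters only in Lemma \ref{le-measure}, and it can be traded for a local one.

\begin{corollary}\label{cor-klt}
Theorem \ref{th-main} holds with no assumption on $K_X$ if the singularities of $X'$ are isolated and log terminal. Hence, on a projective variety with such singularities, a singular K\"ahler-Einstein metric with bounded potentials in the Chern class of an ample line bundle has H\"older continuous potentials.
\end{corollary}

When $f$ is smooth and positive, $\theta+\ddc u$ is a K\"ahler form on $X\setminus N$ by \cite{BEGZ}. Denote by $d_u$ its distance function there. An argument of Li \cite{Li} then turns the logarithmic bound of \cite[Corollary 1.2]{DV} into a power bound; see \cite{GSS} for related estimates on singular spaces.

\begin{corollary}\label{cor-metric}
In the setting of Theorem \ref{th-main}, let $f$ be smooth and positive. There are constants $C,\alpha>0$ such that $d_u(x,y)\le C\dist(x,y)^{\alpha}$ for all $x,y\in X\setminus N$.
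\end{corollary}

Let us describe the proof. We work on a resolution of $X'$ with exceptional divisor $E$, and regularize $u$ by a Kiselman-Legendre transform $v\ge u$ whose loss of positivity is $O(\epsilon)$. H\"older continuity follows at once from the inequality
\begin{equation}\label{ine-goal}
v\le u+C\epsilon|\log\epsilon|.
\end{equation}
At distance at least a fixed power of $\epsilon$ from $E$, this inequality comes from the argument of \cite{BD,DDGHKZ}. Near the fibre $E_a$ over a singular point $a$, we solve one $\dbar$-equation. The weight is essentially a multiple of $v/\epsilon$ plus $\lambda\rho$, where $\rho$ has logarithmic poles along $E$ and $\lambda$ is its log canonical threshold. The curvature of $\lambda\rho$ makes up for the positivity lost by $v$, and its pole prevents the resulting holomorphic section from vanishing at $a$. Comparing this section with $u$ gives \eqref{ine-goal} at one point of $E_a$. The inequality spreads to all of $E_a$ by connectedness, and then to a neighbourhood by Cauchy's estimates.

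From \cite{DV} we take the idea of building sections of powers of $L$ with the help of the positivity of $-K_X$, and comparing them with $u$ through a stability estimate. The use of a weight at its log canonical threshold is borrowed from the Kawamata-Shokurov proof of the base point free theorem \cite[Chapter 3]{KM}, and the spreading along $E_a$ is an analytic analogue of Izumi's theorem \cite{Izu}. No result of \cite{DV} is used. In particular, we need no Ohsawa-Takegoshi extension, no Bergman approximation, no chaining along paths avoiding $N$, and no iteration on the exponent $M$.

Section \ref{sec-res} sets up the resolution and Section \ref{sec-reg} the regularization. The $\dbar$-equation is solved in Section \ref{sec-L2}. We prove Theorem \ref{th-main} in Section \ref{sec-proof} and the corollaries in Section \ref{sec-cor}.

\section{Passing to a resolution of $X'$}\label{sec-res}

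We write $\ddc=\frac{i}{2\pi}\partial\dbar$ and $\omega_{FS}=\ddc\log\sum_j|Z_j|^2$, where $Z_0,\dots,Z_d$ are the homogeneous coordinates. Sections of $\cO(k)$ are measured in the Fubini-Study norm. After adding a smooth function to $u$ and multiplying $\theta,u,f$ by constants, we may assume that $\theta=\Phi^*\omega_{FS}$. Recall that $u$ is bounded. The letter $C$ stands for positive constants which may change from line to line.

Let $S$ be the singular set of $X'$. Hironaka's theorem provides a resolution $\pi:\hX\to X'$, isomorphic over $X'\setminus S$, and an effective divisor $E$ with simple normal crossing support $\pi^{-1}(S)$ such that $-E$ is $\pi$-ample. We denote $\pi^*\omega_{FS}$ by $\theta$ as well. For small $\epsilon_0>0$ and a suitable smooth metric $h$ on $\cO(E)$, the form $\homega:=\theta-\epsilon_0c_1(E,h)$ is K\"ahler. Distances and balls $\B(x,r)$ in $\hX$ refer to $\homega$. Let $s_E$ be the canonical section of $\cO(E)$, and rescale $h$ so that $\rho:=\epsilon_0\log|s_E|_h^2\le-1$. Then
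\begin{equation}\label{ine-rho}
\theta+\ddc\rho\ge\homega,\qquad |\rho|\le C+C|\log\dist(\cdot,E)|.
\end{equation}
If $S$ is empty, we take $\hX=X'$ and $\rho=-1$.

Choose a non-empty affine open set $\Omega\subset X'\setminus S$ over which $\Phi$ is an isomorphism, and regard it as a subset of both $X$ and $\hX$. A $\theta$-psh function on $\Omega$ which is bounded above extends uniquely to each of these manifolds, and the extension preserves inequalities. We identify $\theta$-psh functions on $X$ and on $\hX$ in this way.

For $a\in S$, the fibre $E_a:=\pi^{-1}(a)$ is connected because $X'$ is normal. Since $\theta$ vanishes on $E_a$, the function $u$ is constant there by the maximum principle, and we call its value $u(a)$. Let $U_a$ be the preimage under $\pi$ of a ball around $a$ whose closure contains no other point of $S$.

The Monge-Amp\`ere equation is used only through the following standard stability estimate.

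\begin{lemma}\label{le-stab}
There are constants $\kappa>1$ and $C>0$ such that every $\theta$-psh function $w$ with $I:=\int_\Omega(w-u)_+\,\theta^n\le1$ satisfies $w\le u+CI^{1/\kappa}$.
\end{lemma}

\begin{proof}
We work on $X$. Replacing $w$ by $\max(w,u)$, we may assume $w\ge u$. The integral $\int_X(\sup_Xw-w)\,\theta^n$ is bounded independently of $w$, by compactness of normalized $\theta$-psh functions. So $I\le1$ gives $w\le C$. For such $w$, and since $f\in L^p$, the stability theorem \cite[Proposition 5.3]{GZ} (see also \cite[Section 3]{EGZ}) states that
$$\sup_X(w-u)\le C\Big(\int_X(w-u)f\omega^n\Big)^{\gamma}$$
for some $\gamma\in(0,1)$. The function $J:=\theta^n/\omega^n$ is locally comparable to a sum of squared moduli of holomorphic functions, so a negative power of $J$ is integrable. By H\"older's inequality, $f/J\in L^q(\theta^n)$ for some $q>1$. As $0\le w-u\le C$, a second application of H\"older's inequality gives $\int_X(w-u)f\omega^n\le CI^{1-1/q}$.
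\end{proof}

For a measure locally of the form $\mu=e^{-\psi}\Leb$ with $\psi$ quasi-psh, put $\Ric\mu:=\ddc\psi$.

\begin{lemma}\label{le-measure}
There is a finite measure $\mu$ of this form on $\Omega$ with the following properties.

(i) $\mu\ge\theta^n$, and $\Ric\mu\ge-C_0\theta$ for some constant $C_0\ge0$.

(ii) For each $a\in S$ there is $\lambda>0$ such that $e^{-\lambda\rho}$ is not $\mu$-integrable on any neighbourhood of $E_a$, whereas
$$\int_{U_a\cap\{\rho\ge-T\}}e^{-\lambda\rho}\,d\mu\le CT^n\qquad\text{for all }T\ge1.$$
\end{lemma}

\begin{proof}
By assumption there is a bounded quasi-psh function $\vartheta$ on $X$ such that $\mu:=e^{-\vartheta}\omega^n$ satisfies $\Ric\mu\ge0$. Subtracting a constant from $\vartheta$, we get (i).

Take a projective manifold $W$ dominating both $X$ and $\hX$ birationally, on which the pull-back of $E$ and the Jacobian divisor of $W\to X$ together have simple normal crossing support. In suitable coordinate polydiscs of $W$, the measure $\mu$ is comparable to $\prod_j|z_j|^{2b_j}\Leb$ with $b_j>-1$, and
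$$\rho=\sum_ja_j\log|z_j|^2+O(1),\qquad a_j\ge0.$$
Let $\lambda$ be the minimum of $(b_j+1)/a_j$ over the components of the pull-back of $E_a$. Over $\overline U_a$, the measure $e^{-\lambda\rho}\mu$ is comparable to $\prod_j|z_j|^{2(b_j-\lambda a_j)}\Leb$, and $b_j-\lambda a_j\ge-1$ for all $j$. Equality holds for some component over $a$, which proves the non-integrability. It can hold only if $a_j>0$, and in that case $|z_j|\ge e^{-CT}$ on $\{\rho\ge-T\}$. Each variable therefore contributes a factor at most $CT$ to the integral.
\end{proof}

\section{Regularization of the solution}\label{sec-reg}

From now on $\epsilon>0$ is a sufficiently small parameter and $\ell:=|\log\epsilon|$. All constants are independent of $\epsilon$.

We recall Demailly's regularization \cite{Dem94} on $(\hX,\homega)$. For small $t>0$, put
$$u_t(x):=\int_{T_x\hX}u\big(\operatorname{exph}_x(t\zeta)\big)\,\chi_0(|\zeta|^2)\,d\zeta+K(t+t^2).$$
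Here $\operatorname{exph}$ is the formal holomorphic part of the exponential map, $\chi_0(|\zeta|^2)$ is Demailly's smooth kernel of mass one supported in the unit ball, and $K$ is a large constant. The following facts hold.
\begin{enumerate}
\item[(a)] As $t$ decreases to $0$, $u_t$ decreases to $u$, and $\int_{\hX}(u_t-u)\,\homega^n\le Ct$.
\item[(b)] For small $\epsilon,\delta>0$, the Kiselman-Legendre transform
$$v:=\inf_{0<t\le\delta}\big(u_t+\epsilon\log(\delta/t)\big)$$
is $\big(\theta+C(\epsilon+\delta)\homega\big)$-psh.
\end{enumerate}
See \cite[(1.7) and Lemma 1.12]{BD} and \cite[Lemma 2.3]{DDGHKZ}; the linear term $Kt$ is included as in \cite[Lemma 4.1]{KN} and \cite[Section 2.2]{DDP}. Since $u$ is bounded, differentiating the kernel also gives $|\nabla u_t|\le C/t$.

We take $\delta:=\epsilon^\kappa$, with $\kappa$ as in Lemma \ref{le-stab}, and keep the notation $v$ for the resulting function.

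\begin{lemma}\label{le-reg}
The function $v$ is continuous, and there are constants $A,C>0$ such that

(i) $u\le v\le C$ and $\int_{\hX}(v-u)\,\theta^n\le C\epsilon^\kappa$;

(ii) $\theta+\ddc v\ge-A\epsilon\,\homega$;

(iii) $v(y)\le v(x)+C\epsilon^{-\kappa}e^{(v(x)-u(x))/\epsilon}\dist(x,y)$ for all $x,y\in\hX$.
\end{lemma}

\begin{proof}
We have $u\le v\le u_\delta$, so (i) follows from (a), and (ii) follows from (b). Since $u$ is bounded, the infimum defining $v(x)$ is attained at some $t>0$. From $u_t(x)\ge u(x)$ we get $\epsilon\log(\delta/t)\le v(x)-u(x)$, that is, $1/t\le\epsilon^{-\kappa}e^{(v(x)-u(x))/\epsilon}$. On the other hand,
$$v(y)\le u_t(y)+\epsilon\log(\delta/t)\le v(x)+C\dist(x,y)/t.$$
This proves (iii), and with it the continuity of $v$.
\end{proof}

In particular, for every constant $B\ge0$,
\begin{equation}\label{ine-ball}
v(x)\le u(x)+B\epsilon\ell\quad\Longrightarrow\quad v\le v(x)+\epsilon\ \text{ on }\ \B(x,\epsilon^{B+\kappa+2}).
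\end{equation}
The next estimate is the one behind \cite[Theorem D]{DDGHKZ}.

\begin{lemma}\label{le-away}
We have $v\le u+C\epsilon|\rho|$ on $\hX$.
\end{lemma}

\begin{proof}
By \eqref{ine-rho} and Lemma \ref{le-reg}(ii), the function $w:=(v+A\epsilon\rho)/(1+A\epsilon)$ is $\theta$-psh. Since $v$ is bounded and $\rho<0$, we have $w-C_1\epsilon\le v$ for some constant $C_1$. Lemmas \ref{le-reg}(i) and \ref{le-stab}, applied to $w-C_1\epsilon$, give $w\le u+C\epsilon$. Now use $v=(1+A\epsilon)w+A\epsilon|\rho|$ and $|\rho|\ge1$.
\end{proof}

\section{Sections which do not vanish at a singular point}\label{sec-L2}

We use H\"ormander's $L^2$-estimate in the following form. It is \cite[Corollary 5.3]{Dem12} applied to $F\otimes K_\Omega^{-1}$, with the metric on $K_\Omega^{-1}$ defined by $\mu$.

\begin{theorem}\label{th-dbar}
Let $\omega'$ be a K\"ahler form on the Stein manifold $\Omega$, and let $(F,h)$ be a line bundle on $\Omega$ with a singular Hermitian metric such that $c_1(F,h)+\Ric\mu\ge\omega'$. If $g$ is a $\dbar$-closed $F$-valued $(0,1)$-form with $\int_\Omega|g|^2_{h,\omega'}\,d\mu<\infty$, then $g=\dbar\eta$ for a section $\eta$ of $F$ with
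$$\int_\Omega|\eta|_h^2\,d\mu\le C\int_\Omega|g|^2_{h,\omega'}\,d\mu,$$
where $C$ is a numerical constant.
\end{theorem}

Fix $a\in S$. After a unitary change of coordinates, $a=[1:0:\dots:0]$. Put
$$\beta:=\min_{E_a}v,$$
and note that $\beta\ge u(a)$. The following proposition is the heart of the proof.

\begin{proposition}\label{pro-section}
There are an integer $k$ with $C^{-1}\le k\epsilon\le C$ and a holomorphic section $s$ of $\pi^*\cO(k)$ on $\hX$ such that $s=Z_0^k$ on $E_a$ and
\begin{equation}\label{ine-section}
\beta+\frac1k\log|s|^2\le u+C\epsilon\ell\qquad\text{on }\hX.
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1. The weight.} Let $\mu,C_0,\lambda$ be given by Lemma \ref{le-measure}, and fix an integer $m_0\ge\lambda+C_0+2$. Put
$$m:=\Big\lfloor\frac{\lambda}{A\epsilon}\Big\rfloor,\qquad k:=m+m_0,\qquad\varphi:=m(v-\beta)+\lambda\rho-\log|\rho|.$$
Then $\lambda/A\le k\epsilon\le C$. Since $\ddc\rho\ge-\theta$ and $\rho\le-1$, we have on $\Omega$
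$$\omega':=2\theta-\ddc\log|\rho|=2\theta+\frac{\ddc\rho}{|\rho|}+\frac{d\rho\wedge d^c\rho}{\rho^2}\ \ge\ \theta+\frac{d\rho\wedge d^c\rho}{\rho^2}.$$
So $\omega'$ is a K\"ahler form on $\Omega$, and $|\dbar\rho|_{\omega'}\le C|\rho|$. By \eqref{ine-rho} and Lemma \ref{le-reg}(ii),
$$m(\theta+\ddc v)+\lambda(\theta+\ddc\rho)\ge(\lambda-mA\epsilon)\,\homega\ge0.$$
It follows that $k\theta+\ddc\varphi+\Ric\mu\ge(m_0-\lambda-2-C_0)\theta+\omega'\ge\omega'$. Thus Theorem \ref{th-dbar} applies to $\cO(k)$ with the metric $|\cdot|^2e^{-\varphi}$.

\medskip\noindent
\textbf{Step 2. The $\dbar$-equation.} Let $T:=\epsilon^{-2}$ and $V:=U_a\cap\{\rho\le-T\}$. By \eqref{ine-rho}, every $x\in V$ is at distance at most $Ce^{-T/C}$ from some $y\in E_a$. In particular $V\Subset U_a$, and Lemma \ref{le-reg}(iii) gives
$$\beta\le v(y)\le v(x)+C\epsilon^{-\kappa}e^{C/\epsilon}e^{-T/C}\le v(x)+\epsilon.$$
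Hence
\begin{equation}\label{ine-V}
e^{-m(v-\beta)}\le C\qquad\text{on }V.
\end{equation}
Fix a smooth function $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. Define $\sigma:=\chi(\rho/T)Z_0^k$ on $U_a$ and $\sigma:=0$ elsewhere. The form $\dbar\sigma$ is supported in $V\cap\{\rho\ge-2T\}$, where it satisfies $|\dbar\sigma|_{\omega'}\le C|\rho|/T\le C$. By Theorem \ref{th-dbar}, \eqref{ine-V} and Lemma \ref{le-measure}(ii), there is a solution of $\dbar\eta=\dbar\sigma$ on $\Omega$ with
\begin{equation}\label{ine-eta}
\int_\Omega|\eta|^2e^{-\varphi}\,d\mu\le CT\int_{U_a\cap\{\rho\ge-2T\}}e^{-\lambda\rho}\,d\mu\le CT^{n+1}.
\end{equation}
The section $s:=\sigma-\eta$ is holomorphic on $\Omega$. We have $\varphi\le m(v-\beta)$, and $\mu$ is finite and dominates $\theta^n$. So \eqref{ine-V} and \eqref{ine-eta} give
\begin{equation}\label{ine-s}
\int_\Omega|s|^2e^{-m(v-\beta)}\,\theta^n\le C\epsilon^{-2n-2}.
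\end{equation}
Being square integrable, $s$ extends holomorphically to $X'\setminus S$, and then to $X'$ by normality. Near $a$ we have $\eta=Z_0^k-s$, which is continuous. Since $v$ is bounded, \eqref{ine-eta} shows that $|\eta|^2e^{-\lambda\rho}$ is $\mu$-integrable. By Lemma \ref{le-measure}(ii) this forces $\eta(a)=0$. In other words, $s=Z_0^k$ on $E_a$.

\medskip\noindent
\textbf{Step 3. Comparison with $u$.} The function $w:=\beta+\frac1k\log|s|^2$ is $\theta$-psh. As $m_0(v-\beta)$ is bounded, \eqref{ine-s} gives
$$\int_\Omega e^{k(w-v)}\,\theta^n\le C\epsilon^{-2n-2}.$$
Let $B:=(2n+2+\kappa)A/\lambda$. Using $t_+\le e^{kt}$ and $k\epsilon\ge\lambda/A$, we obtain
$$(w-B\epsilon\ell-u)_+\le e^{k(w-B\epsilon\ell-v)}+(v-u)\le\epsilon^{2n+2+\kappa}e^{k(w-v)}+(v-u).$$
The integral of the right-hand side against $\theta^n$ is at most $C\epsilon^\kappa$, by the previous bound and Lemma \ref{le-reg}(i). Lemma \ref{le-stab} now gives $w-B\epsilon\ell\le u+C\epsilon$, which implies \eqref{ine-section}.
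\end{proof}

\section{Continuity across the exceptional divisor}\label{sec-proof}

We keep the notation of Section \ref{sec-L2}, and bound first $v$ from above and then $u$ from below near $E_a$. Recall the Skoda-Tian estimate \cite[Proposition 2.1]{Tian}: on a compact K\"ahler manifold $(D,\omega_D)$ there is $\alpha_0>0$ such that the integrals of $e^{\alpha_0(\sup\psi-\psi)}$ are uniformly bounded as $\psi$ runs over the $\omega_D$-psh functions.

\begin{lemma}\label{le-upper}
There is a constant $B_1\ge1$ such that $v\le u(a)+C\epsilon\ell$ on $\B(x,\epsilon^{B_1})$ for every $x\in E_a$.
\end{lemma}

\begin{proof}
On $E_a$ we have $|s|=1$, so \eqref{ine-section} reads $\min_{E_a}v\le u(a)+C\epsilon\ell$.

Let $D$ be an irreducible component of $E_a$, and suppose that $v(x)\le u(a)+B\epsilon\ell$ at some point $x\in D$. By \eqref{ine-ball}, we have $v\le u(a)+(B+1)\epsilon\ell$ on $D\cap\B(x,r)$, where $r:=\epsilon^{B+\kappa+2}$. This set has volume at least $r^{2n-2}/C$ in $D$. Since $\theta|_D=0$, the function $v/(A\epsilon)$ is $\homega$-psh on the manifold $D$, and the Skoda-Tian estimate gives
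$$r^{2n-2}\exp\Big(\frac{\alpha_0}{A\epsilon}\big(\max_Dv-u(a)-(B+1)\epsilon\ell\big)\Big)\le C.$$
Taking logarithms, we get $\max_Dv\le u(a)+B'\epsilon\ell$, where $B'$ depends on $B$ but not on $x$ or $\epsilon$.

The divisor $E_a$ is connected and has finitely many components. Starting from a point where $v|_{E_a}$ is minimal and passing from each component to those which meet it, we obtain $v\le u(a)+C\epsilon\ell$ on $E_a$. One more application of \eqref{ine-ball} finishes the proof.
\end{proof}

\begin{lemma}\label{le-lower}
There is a constant $B_2\ge B_1$ such that $u\ge u(a)-C\epsilon\ell$ on $\B(x,\epsilon^{B_2})$ for every $x\in E_a$.
\end{lemma}

\begin{proof}
On $\B(x,\epsilon^{B_1})$ we have $u\le v\le\beta+C\epsilon\ell$ by Lemma \ref{le-upper}. Since $k\epsilon\le C$, the inequality \eqref{ine-section} gives $|s|\le\epsilon^{-C_1}$ on this ball, for some constant $C_1>0$. On the same ball, $|Z_0|^{2k}\ge(1-C\epsilon^2)^k\ge1/2$. Hence the holomorphic function $G:=s/Z_0^k$ is bounded there by $2\epsilon^{-C_1}$, and $G(x)=1$.

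By Cauchy's estimates, $|G-1|\le1/2$ on $\B(x,\epsilon^{B_2})$ with $B_2:=B_1+C_1+1$. So $|s|^2\ge1/8$ on this smaller ball, and \eqref{ine-section} gives there
$$u\ge\beta-k^{-1}\log8-C\epsilon\ell\ge u(a)-C\epsilon\ell.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-main}]
Since $S$ is finite, Lemmas \ref{le-upper} and \ref{le-lower} show that $v\le u+C\epsilon\ell$ at all points within distance $\epsilon^{B_2}$ of $E$, for some constant $B_2$. At the other points $|\rho|\le C\ell$ by \eqref{ine-rho}, and the same inequality follows from Lemma \ref{le-away}. Thus \eqref{ine-goal} holds on $\hX$. By Lemma \ref{le-reg}(iii), there is a constant $B>0$ such that
$$u(y)\le v(y)\le u(x)+C\epsilon\ell+C\epsilon^{-B}\dist(x,y)$$
for all $x,y\in\hX$ and all small $\epsilon$. For nearby points, the choice $\epsilon=\dist(x,y)^{1/(B+1)}$ shows that $u$ is H\"older continuous on $\hX$.

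It remains to return to $X$. As $u$ is constant on the fibres of $\pi$, we can write $u=u'\circ\pi$ on $\hX$. Let $d_{FS}$ be the Fubini-Study distance. The function $d_{FS}(\pi(x),\pi(y))^2$ is comparable to a real analytic function on the compact manifold $\hX\times\hX$, and its zero set is $\{\pi(x)=\pi(y)\}$. By {\L}ojasiewicz's inequality \cite[Section 6]{BM}, there is $\tau>0$ such that for all $x,y\in\hX$ we can find $x',y'$ with $\pi(x')=\pi(y')$ and
$$\dist(x,x')+\dist(y,y')\le C\,d_{FS}(\pi(x),\pi(y))^\tau.$$
Since $u(x')=u(y')$, it follows that $u'$ is H\"older continuous on $X'$. The map $\Phi$ is Lipschitz, so $u'\circ\Phi$ is H\"older continuous on $X$. This continuous function is $\theta$-psh on $\Omega$, hence on $X$, and it agrees with $u$ on $\Omega$, hence everywhere. Finally, $t^\alpha|\log t|^M$ is bounded on bounded intervals for all $\alpha,M>0$, which gives the last assertion.
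\end{proof}

\section{Log terminal singularities and Monge-Amp\`ere metrics}\label{sec-cor}

\begin{proof}[Proof of Corollary \ref{cor-klt}]
We only have to produce the measure of Lemma \ref{le-measure}. Choose $r$ such that $rK_{X'}$ is Cartier, and a smooth Hermitian metric on this line bundle. Let $\mu$ be the adapted measure of \cite{EGZ}, given by $|\xi\wedge\bar\xi|^{1/r}/\|\xi\|^{2/r}$ for any local generator $\xi$. Its Ricci form is locally the restriction of a smooth ambient form, so $\Ric\mu\ge-C_0\theta$.

If $dz_I$ is a wedge product of $n$ differentials of ambient affine coordinates, then $(dz_I)^{\otimes r}/\xi$ is holomorphic off $S$, hence locally bounded by normality. Therefore $\theta^n\le C\mu$, and (i) holds after rescaling $\mu$. Since $X'$ is log terminal, $\mu$ is locally comparable on $\hX$ to $\prod_j|z_j|^{2b_j}\Leb$ with $b_j>-1$. So $\mu$ is finite, and the proof of (ii) applies with $W=\hX$.

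The volume form of a K\"ahler-Einstein metric with bounded potentials is a bounded multiple of $\mu$. As $b_j>-1$, it has an $L^p$ density on $\hX$ for some $p>1$, and the first assertion applies with $X=\hX$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-metric}]
We follow \cite{Li}; balls are now taken in $X$. Let $2\alpha\le1$ be a H\"older exponent of $u$. Multiplying by a cut-off function and integrating by parts against $u-u(x)$, we get
$$\int_{\B(x,r)}(\theta+\ddc u)\wedge\omega^{n-1}\le Cr^{2n-2+2\alpha}$$
for all $x\in X$ and small $r$. Fix $y\notin N$ and $R>0$, and put $\phi:=\min(d_u(\cdot,y),R)$. This function is bounded and locally Lipschitz on $X\setminus N$, and $|\nabla\phi|^2\le C\operatorname{tr}_\omega(\theta+\ddc u)$ almost everywhere. Since $N$ has real codimension at least two, $\phi$ belongs to $W^{1,2}(X)$, and $\int_{\B(x,r)}|\nabla\phi|^2\omega^n\le Cr^{2n-2+2\alpha}$. Morrey's lemma \cite[Theorem 7.19]{GT} gives $\phi(x)=\phi(x)-\phi(y)\le C\dist(x,y)^\alpha$ for $x\notin N$, with $C$ independent of $y$ and $R$. We conclude by letting $R\to\infty$.
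\end{proof}

\end{document}
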